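\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}
\def\sgn{\operatorname{sgn}}
\def\Re{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Resolution of KP--II solutions into line solitons]{Positive soliton data for arbitrary potentials and the resolution of KP--II solutions on the cylinder into line solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach real and regular soliton data to every square integrable solution of the Kadomtsev--Petviashvili II equation on $\R\times\T$. We prove that in each region $x>ct$, $c>0$, the solution converges in $L^2$ to the sum of the line solitons prescribed by these data. No smallness, smoothness or further decay is assumed. Mizumachi and Tzvetkov obtained such convergence for small perturbations of one line soliton. The data are built one component at a time from linear relations with nonnegative coefficients, which resemble those in the construction of reducible $\mathtt M$--curves by Abenda and Grinevich. We also prove that all KdV multisolitons are stable under periodic transverse perturbations in $L^2$.
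\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The regular multi--line solitons of the KP--II equation
\begin{equation}\label{KP}
u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}=0
\end{equation}
are described by totally nonnegative Grassmannians \cite{KW}, and its real regular finite--gap solutions by divisors on $\mathtt M$--curves \cite{DN}. Abenda and Grinevich \cite{AG} showed that the first description is a degeneration of the second. They assemble a reducible curve from a planar network with positive weights, and each trivalent white vertex contributes a linear relation between three wave functions. A sign argument then places a divisor point in every finite oval, and the degree of the divisor leaves no room for other points.

That construction starts from a soliton. Here we decide which solitons \textbf{emerge from an arbitrary initial datum}. We work on the cylinder $\R_x\times\T_y$, where the line solitons
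\[
Q_\kappa(x-4\kappa^2t),\qquad Q_\kappa(x)=2\kappa^2\operatorname{sech}^2(\kappa x),
\]
have finite norm, and where \eqref{KP} is globally well posed in $L^2$ \cite{MST}. Linear waves move to the left and solitons move to the right. The soliton resolution conjecture therefore predicts that in each region $x>ct$, $c>0$, every solution approaches a finite sum of line solitons.

For the KdV equation with decaying data this is the theorem of Eckhaus and Schuur \cite{ES}. For KP--II on the cylinder, the best result known to us is due to Mizumachi and Tzvetkov \cite{MT} and concerns data close to one line soliton. On the plane there are stability theorems for a line soliton \cite{Miz,Po}, and rigidity and decay theorems for localized solutions \cite{BM,KM,MMPP}; see \cite{KS} for the large data problem. Two difficulties separate KP--II from KdV. Its Lax operator is not self--adjoint, and among its classical conservation laws only the $L^2$ norm is known to be coercive \cite{HST}. Positivity removes both. In this paper:
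\begin{enumerate}
\item We show that the discrete Floquet multipliers of any real potential in $L^2$ are positive, and we bound them by a sharp trace inequality;
\item We prove the predicted resolution in all regions $x>ct$, $c>0$, for \textbf{all} data in $L^2$, and we identify the solitons from the initial datum;
\item We prove the transverse stability of all KdV multisolitons, and we show that no other solution carries all its mass to the right at positive speed.
\end{enumerate}
Of the part of the solution which is left behind we determine only the norm.

Several of our tools come from earlier work. The successive removal of ground states goes back to Crum \cite{Cr}, its KP version is due to Matveev \cite{Mat}, and Benguria and Loss \cite{BL} used it for trace inequalities. Miura maps entered $L^2$ stability theory in \cite{MV,MT,AMV}. Monotone weighted masses are due to Martel and Merle \cite{MM}, and were adapted to KP--II and its modified equation in \cite{BM,KM}. Our stability proof follows the variational strategy used for KdV in \cite{KV}.

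\smallskip
\paragraph{\textbf{Outline of the main construction}}
The heat operator with a real potential has a positive ground state whenever it has a bound state. Removing ground states one after another, we obtain a chain of solutions of \eqref{KP}. A member far down the chain plays the role of the vacuum: a monotonicity formula shows that it vanishes asymptotically in $x>ct$.

We then go back up the chain. At large times each wave function satisfies locally a three--term linear relation with nonnegative coefficients, which is our counterpart of the relation at a white vertex in \cite{AG}. A change of sign forces a soliton on the corresponding ray. The mass then plays the part of the degree of the divisor: the solitons so found exhaust it, and nothing else is present.

\smallskip
\paragraph{\textbf{Plan of the paper}}
Section \ref{s2} and Appendix \ref{app} collect the background, and Section \ref{s3} states the theorems. Section \ref{s4} studies positive wave functions at a fixed time. Sections \ref{s5} and \ref{s6} contain the proofs of the two main theorems. Section \ref{s7} treats stability and an example.

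\smallskip
\paragraph{\textbf{Notations}}
\begin{enumerate}
\item $\T=\R/\Z$ (other periods are obtained by scaling). All potentials are real;
\item Integrals without limits, the spaces $H^s$ and the $L^2$ norm $\|\cdot\|$ refer to $\R\times\T$. The $L^2$ norm on $\{x>X\}$ is $\|\cdot\|_{x>X}$, and $\av f(x)=\int_0^1f(x,y)\,dy$;
\item $\mu(\kappa)=\|Q_\kappa\|^2=\frac{16}3\kappa^3$;
\item $f(\cdot+z)$ is the translate of $f$ in $x$. If $I$ is a unit interval, then $I^*$ is the concentric interval of length $3$.
\end{enumerate}

\section{KP--II on the cylinder and the heat operator}\label{s2}

\subsection{The Cauchy problem}
Molinet, Saut and Tzvetkov \cite{MST} proved that \eqref{KP}, in Duhamel form, is globally well posed in $H^s$ for all $s\ge0$. Thus it defines a continuous flow $\Phi_t$ on $L^2$ which preserves the norm, and data in $H^s$ give solutions in $C(\R;H^s)$.

Let $\D$ be the dense set of $u\in H^\infty$ such that $u_y=q_x$ for some $q\in H^\infty$; then $\av q=0$. Applying $\partial_x^{-1}\partial_y$ to the Duhamel formula, we see that $\D$ is invariant and that solutions in $\D$ belong to $C^1(\R;H^\infty)$. If $u$ is such a solution and $U$ is a curve in $\D$ which satisfies \eqref{KP} with an error $F$, integration by parts gives
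\begin{equation}\label{gron}
\tfrac{d}{dt}\|u-U\|\le3\|U_x\|_{L^\infty}\|u-U\|+\|F\|.
\end{equation}
In $\D$, equation \eqref{KP} is equivalent to $\partial_tL_u=[B,L_u]$, where
\[
L_u=\partial_y-\partial_x^2-u,\qquad B=-4\partial_x^3-6u\partial_x-3u_x-3q .
\]

\subsection{The discrete spectrum and the ground state}
For $u\in L^2$ let $\Sigma(u)$ be the set of $\lambda$ with $\Re\lambda>0$ such that $(L_u+\lambda)\varphi=0$ has a solution $\varphi\neq0$ with $\varphi,\varphi_y,\varphi_{xx}\in L^2$. It is invariant under $\lambda\mapsto\lambda+2\pi i$.

The symbol of $(L_0+\lambda)^{-1}$ is square integrable, and its $L^2$ norm tends to zero as $\Re\lambda\to\infty$. So $A_u=u(L_0+\lambda)^{-1}$ is a Hilbert--Schmidt operator, and $\Sigma(u)$ is the zero set of the holomorphic function $\Delta_u(\lambda)=\det_2(1-A_u)$; see \cite[Ch.~9]{Si}. On bounded subsets of $L^2$ this function is Lipschitz in $u$, locally uniformly in $\lambda$, and it tends uniformly to $1$ as $\Re\lambda\to\infty$. Define $\kappa(u)\ge0$ by
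\[
\kappa(u)^2=\max\big(\{0\}\cup\Re\Sigma(u)\big).
\]
By Hurwitz's theorem, $\kappa(u)$ is continuous on $L^2$.

If $w=Q_\kappa(\cdot+X)$ and $X\to\infty$, then $A_uA_w\to0$ in trace norm, because translations tend weakly to zero. Hence $\Delta_{u+w}\to\Delta_u\Delta_{Q_\kappa}$. Separation of variables gives $\Sigma(Q_\kappa)=\kappa^2+2\pi i\Z$, and therefore
\begin{equation}\label{far}
\kappa\big(u+Q_\kappa(\cdot+X)\big)\to\max(\kappa(u),\kappa),\qquad X\to\infty .
\end{equation}

\begin{lemma}\label{ground}\textbf{The ground state.}
Let $u\in H^\infty$ and $\kappa=\kappa(u)>0$. Then $\kappa^2$ is an algebraically simple eigenvalue of $-L_u$, with a positive eigenfunction $\varphi\in H^\infty$. All derivatives of $\log\varphi$ are bounded in terms of Sobolev norms of $u$.
\end{lemma}

\begin{proof}
The period map of $\psi_y=\psi_{xx}+u\psi$ on $L^2(\R)$ has a strictly positive kernel. By Duhamel's formula it is a compact perturbation of $e^{\partial_x^2}$. Its spectrum outside the closed unit disk is $\{e^\lambda:\lambda\in\Sigma(u)\}$, so its spectral radius $e^{\kappa^2}$ is a pole of the resolvent. For an irreducible positive operator such a pole is a simple eigenvalue, with positive eigenvectors for the operator and for its transpose \cite[Theorem V.5.2]{Sch}. This gives $\varphi>0$ and a transposed eigenfunction $\varphi^*>0$, and $\int\varphi\varphi^*>0$ gives algebraic simplicity. The last assertion follows from the parabolic Harnack inequality, periodicity in $y$ and interior estimates.
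\end{proof}

\section{Soliton data of an arbitrary potential: the main construction}\label{s3}

For a finite set $S\subset(0,\infty)$ let $\M(S)$ be the family of KdV multisoliton profiles with parameters $S$, regarded as functions on the cylinder, and let $\M(\emptyset)=\{0\}$. It is parametrized by a positroid cell (Appendix \ref{app}).

\smallskip
\textbf{Main construction.} {\sl To $u_0\in L^2$ we associate potentials $u^{(0)}=u_0,u^{(1)},\dots$ in $L^2$ by
\[
\kappa_j=\kappa(u^{(j-1)}),\qquad u^{(j)}=u^{(j-1)}+2\partial_x^2\log\varphi_j,
\]
where $\varphi_j>0$ is a decaying solution of $(L_{u^{(j-1)}}+\kappa_j^2)\varphi_j=0$. If $\kappa_{J+1}=0$ we stop after $J$ steps. Otherwise we set $J=\infty$.}
\smallskip

Proposition \ref{step} shows that each step can be carried out.

\begin{theorem}\label{T1}\textbf{Reality of the soliton data.}
For every $u_0\in L^2$ the numbers $\kappa_j$ are strictly decreasing, and for all $t$
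\[
\Sigma(\Phi_tu_0)=\{\kappa_j^2:\kappa_j>0\}+2\pi i\Z,\qquad \frac{16}3\sum_j\kappa_j^3\le\|u_0\|^2 .
\]
\end{theorem}

\begin{theorem}\label{T2}\textbf{Resolution into line solitons.}
Let $u_0\in L^2$ and $u(t)=\Phi_tu_0$. There are functions $x_j(t)=4\kappa_j^2t+O(t^{2/3})$ such that, for every finite $N$ with $0\le N\le J$ and every $c>4\kappa_{N+1}^2$,
\begin{equation}\label{main}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NQ_{\kappa_j}(\cdot-x_j(t))\Big\|_{x>ct}=0 .
\end{equation}
On the whole cylinder, the squared norm of this difference tends to $\|u_0\|^2-\sum_{j\le N}\mu(\kappa_j)$.
\end{theorem}

Every $c>0$ is covered by some $N$. By the symmetry $(x,t)\mapsto(-x,-t)$, the same solitons appear as $t\to-\infty$.

\begin{theorem}\label{T3}\textbf{Transverse stability of multisolitons.}
Let $S=\{s_1>\dots>s_N\}$ and $\varepsilon>0$. There is $\delta>0$ such that $\operatorname{dist}_{L^2}(u_0,\M(S))<\delta$ implies
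\[
\sup_{t\in\R}\operatorname{dist}_{L^2}(\Phi_tu_0,\M(S))<\varepsilon,\qquad |\kappa_j-s_j|<\varepsilon\ \ (j\le N),\qquad\kappa_{N+1}<\varepsilon .
\]
\end{theorem}

\begin{corollary}\label{rigid}\textbf{Solutions without radiation.}
Suppose that the lower limit of $\int_{x<ct}(\Phi_tu_0)^2$ as $t\to+\infty$ is zero for some $c>0$. Then $u_0\in\M(S)$ for some finite $S$. In particular, $u_0$ does not depend on $y$.
\end{corollary}

\section{A system of positive wave functions}\label{s4}

Consecutive potentials of the chain are joined by the following object.

\begin{definition}\textbf{Links.}
A link of level $\kappa\ge0$ is a real function $h$ on $\R^2$ such that $h-\kappa^2y$ is $1$--periodic in $y$, the functions $h,h_y,h_{xx}$ are locally square integrable, and
\[
v=h_x,\qquad E=h_y-v^2
\]
satisfy $E,v_x\in L^2(\R\times\T)$. Its \textbf{upper and lower potentials} and its \textbf{energy density} are
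\[
u=E-v_x,\qquad\tilde u=E+v_x,\qquad{\mathcal E}=E^2+v_x^2=\tfrac12(u^2+\tilde u^2).
\]
Put $\varphi=e^{h-\kappa^2y}$. The link is \textbf{bound} if $\kappa>0$ and $\av\varphi(x)\to0$ as $|x|\to\infty$.
\end{definition}

By the parabolic embedding theorems \cite[Ch.~II]{LSU}, $h$ is H\"older continuous, and locally $v\in L^\infty_yL^2_x\cap L^6$. This justifies the computations below by mollification. The function $\psi=e^h$ solves $\psi_y=\psi_{xx}+u\psi$, and $f=e^{-h}$ solves $-f_y=f_{xx}+\tilde uf$. The reflection $h(x,y)\mapsto-h(x,-y)$ exchanges the roles of the two potentials. We have
\begin{equation}\label{id}
v_y=(E+v^2)_x,\qquad\av{v^2}=\kappa^2-\av E .
\end{equation}
Since $u^2-\tilde u^2=-4Ev_x$ and $\av{h_yv_x}=\partial_x\av{h_yv}$, we also have
\begin{equation}\label{flux}
\av{u^2-\tilde u^2}=-P',\qquad P=4\av{Ev+\tfrac23v^3}.
\end{equation}
Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Then
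\begin{equation}\label{cut}
\int\chi(x-z)(u^2-\tilde u^2)=\int_\R\chi'(x-z)P(x)\,dx-P(+\infty).
\end{equation}

\subsection{Local bounds and limits}

\begin{lemma}\label{local}
Let $\kappa\le M$ and $\int{\mathcal E}\le M^2$. For a unit interval $I$ put ${\mathcal E}_I=\int_{I^*\times\T}{\mathcal E}$. There is a number $c_I$, a weighted mean of $v$ on $I^*\times\T$, such that
\[
\|v-c_I\|_{L^2_yL^\infty_x(I^*)}+\|v^2-\kappa^2\|_{L^2(I\times\T)}+|c_I^2-\kappa^2|\le C{\mathcal E}_I^{1/2},
\]
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
By \eqref{id}, $\|v\|_{L^2(I^*\times\T)}\le C$. Take a cutoff $0\le\zeta\in C_c^\infty(I^*)$ equal to $1$ on $I$. Let $\bar v(y)$ be the mean of $v(\cdot,y)$ with weight $\zeta$, and let $c_I=\int_0^1\bar v\,dy$, so that $|c_I|\le C$. We have
\[
\frac d{dy}\int_\R\zeta v\,dx=\int_\R(2\zeta vv_x-\zeta'E)\,dx .
\]
Thus $|\bar v-c_I|\le C{\mathcal E}_I^{1/2}$. Also $|v-\bar v|\le\sqrt3\,\|v_x(\cdot,y)\|_{L^2(I^*)}$ on $I^*$. This bounds the first term.

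Next let $\sigma(y)=\int_\R\zeta^2v^2dx$. Then
\[
\sigma'=-2\int_\R(\zeta^2v)_xE\,dx-\frac83\int_\R\zeta\zeta'v^3dx .
\]
Integrating in $y$ gives $\sup\sigma\le C+C(\sup\sigma)^{1/2}\|v\|^2_{L^2_yL^\infty_x(I^*)}$, so $\sup\sigma\le C$. Hence
\[
\|v^2-c_I^2\|_{L^2(I\times\T)}\le\|v-c_I\|_{L^2_yL^\infty_x(I)}\|v+c_I\|_{L^\infty_yL^2_x(I)}\le C{\mathcal E}_I^{1/2}.
\]
Integrating the second identity in \eqref{id} over $I$ now gives $|c_I^2-\kappa^2|\le C{\mathcal E}_I^{1/2}$, and the lemma follows.
\end{proof}

Let $h_k$ be links of bounded energy whose levels tend to $\kappa$, and let $z_k\in\R$. By Lemma \ref{local}, the derivatives $\partial_xh_k$, $\partial_x^2h_k$, $\partial_yh_k$ are bounded in $L^2(I\times\T)$, uniformly in $I$ and $k$. So, after subtracting constants, a subsequence of $h_k(\cdot+z_k)$ converges locally uniformly to a link of level $\kappa$. Along it the functions $v$ converge in $L^4_{\rm loc}$, both potentials converge weakly in $L^2$, and the functions $P$ converge as distributions. We call any link so obtained a \textbf{limit at $z_k$}.

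\subsection{The linear relation}

\begin{lemma}\label{vertex}
Let $h$ be a link of level $\kappa>0$ with lower potential $U\in\M(S)$, where $S\subset(0,\kappa)$. Let $F_\pm$ be the positive solutions of $F''+UF=\kappa^2F$ comparable to $e^{\pm\kappa x}$. Then
\begin{equation}\label{rel}
1/\varphi=aF_++bF_-,\qquad a,b\ge0 .
\end{equation}
The upper potential lies in $\M(S\cup\{\kappa\})$ if $ab>0$, and in $\M(S)$ if $ab=0$.
\end{lemma}

\begin{proof}
The Fourier coefficients $f_\eta(x)$, $\eta\in2\pi\Z$, of $1/\varphi$ satisfy $f_\eta''+Uf_\eta=(\kappa^2-i\eta)f_\eta$. Positivity gives $f_0=aF_++bF_-$ with $a,b\ge0$, and $|f_\eta|\le f_0=O(e^{\kappa|x|})$. For $\eta\ne0$ we have $\Re\sqrt{\kappa^2-i\eta}>\kappa$. Since $U$ decays exponentially, $f_\eta$ must then decay exponentially at both ends. As $\partial_x^2+U$ is self--adjoint, $f_\eta=0$. The last assertion is property (A2) in Appendix \ref{app}.
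\end{proof}

For $U=0$ the lemma gives
\begin{equation}\label{kink}
v=-\kappa\tanh\kappa(x-s),\quad s\in[-\infty,\infty],\qquad |P|=4\,|\kappa^2v-\tfrac13v^3|\le\tfrac12\mu(\kappa).
\end{equation}
By reflection, a link of level $\kappa>0$ with \emph{upper} potential $0$ has $\varphi=ae^{\kappa x}+be^{-\kappa x}$ with $a,b\ge0$.

\begin{remark}\textbf{The divisor number.}
In the terminology of \cite{AG}, the relation \eqref{rel} has the divisor number $\gamma=aF_+/(aF_++bF_-)$, and positivity confines it to $[0,1]$. Over the vacuum $v=\kappa(1-2\gamma)$. A soliton is thus a passage of the divisor point across this interval, and we shall detect it by the sign of $v$.
\end{remark}

\subsection{Bound links}

\begin{lemma}\label{tails}
\begin{enumerate}
\item A link of positive level is bound if and only if $v+\kappa\sgn x\in L^2$. In this case
\begin{equation}\label{mass}
P(\pm\infty)=\mp\tfrac12\mu(\kappa),\qquad\|\tilde u\|^2=\|u\|^2-\mu(\kappa).
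\end{equation}
\item Let $h_k$ be bound links of bounded energy with levels $\beta_k\to\kappa>0$. Suppose that $\|u_k\|_{x>X_k-R}\to0$ for every $R$. Then
\[
\int_{x>X_k}\big({\mathcal E}_k+(v_k+\beta_k)^2\big)\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the setting of (2), let $z_k$ maximize $\av{\varphi_k}$ on $[X_k,\infty)$. A limit at $z_k$ has upper potential $0$, so $\varphi=ae^{\kappa x}+be^{-\kappa x}$. Maximality forces $a=0$. Then $\varphi$ is strictly decreasing, so maximality also forces $z_k-X_k\to0$. Hence
\begin{equation}\label{right}
\text{every limit at $X_k$ has $v=-\kappa$ and $E=0$.}
\end{equation}
Apply this to a single bound link with $X_k\to\infty$, and then to its mirror image in $x$. We obtain the values $P(\pm\infty)$, and \eqref{flux} gives \eqref{mass}.

We return to (2). By \eqref{cut}, \eqref{mass} and \eqref{right} we have $\int_{x>X_k}{\mathcal E}_k\to0$. The same holds with $X_k-1$ in place of $X_k$. Since \eqref{right} applies to every sequence $X_k'\ge X_k$, the numbers $c_I$ tend to $-\kappa$ uniformly over $I\subset[X_k,\infty)$. Lemma \ref{local} then gives $\int_{I\times\T}(v_k+\beta_k)^2\le C({\mathcal E}_k)_I$ for these $I$ and large $k$. Summing over $I$ proves (2).

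In particular, a bound link has $v+\kappa\sgn x\in L^2$. Conversely, this condition gives $\av h=-\kappa|x|+O(1+|x|^{1/2})$. The oscillation of $h$ on unit squares is bounded, so the link is bound.
\end{proof}

By \eqref{mass}, the level and the energy of a bound link are controlled by $\|u\|$ alone.

\section{Proof of Theorem \ref{T1}}\label{s5}

\subsection{The evolution of a smooth link}

\begin{lemma}\label{smooth}
Let $u(t)$ be a solution in $\D$ with $\kappa=\kappa(u(0))>0$. Then $\kappa(u(t))=\kappa$ for all $t$, and the ground state defines a bound link $h(t)=\kappa^2y+\log\varphi(t)$. Its lower potential is a solution in $\D$, and
\begin{equation}\label{spec}
\Sigma(u)=\Sigma(\tilde u)\cup(\kappa^2+2\pi i\Z).
\end{equation}
Moreover, with $m=v+\kappa$,
\begin{align}
(\partial_t+4\kappa^2\partial_x)\av v&=-\partial_x\av{v_{xx}+4v(v^2-\kappa^2)+6Ev},\label{lawv}\\
(\partial_t+\partial_x^3)\av{m^2}&=\partial_x\av G,\qquad G=3v_x^2+3(E-2\kappa m)^2-8\kappa m^3 .\label{lawm}
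\end{align}
\end{lemma}

\begin{proof}
First fix a time at which $\kappa(u)>0$. By Lemma \ref{ground} the function $P$ is bounded, so \eqref{flux} gives $\tilde u\in L^2$. Thus $h$ is a bound link. The function $w=v_x\in L^2$ solves $w_y=w_{xx}+2(vw)_x+u_{xx}$. Summing interior estimates over unit intervals gives $w\in H^\infty$, with bounds in terms of Sobolev norms of $u$. Hence $E$ and $v_y$ lie in $H^\infty$, and $\tilde u\in\D$ with $\tilde q=q+2v_y$.

The relation $(\partial_x-v)L_u=L_{\tilde u}(\partial_x-v)$ sends eigenfunctions for $u$ to eigenfunctions for $\tilde u$. It annihilates only those of the form $g(y)\varphi$, whose eigenvalues lie in $\kappa^2+2\pi i\Z$. Its transpose sends transposed eigenfunctions for $\tilde u$ to transposed eigenfunctions for $u$. It annihilates none of them, since $g(y)/\varphi\notin L^2$ for $g\ne0$. The operators $L_u+\lambda$ and $L_{\tilde u}+\lambda$ have index zero, so \eqref{spec} follows.

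Now let $t$ vary. As long as $\lambda(t)=\kappa(u(t))^2$ is positive it is a simple eigenvalue, so $\lambda$ and $\varphi$ are $C^1$ in $t$. The Lax equation gives
\[
(L_u+\lambda)(\varphi_t-B\varphi)=-\dot\lambda\varphi .
\]
By algebraic simplicity $\dot\lambda=0$, and by continuity $\lambda$ is constant on $\R$. After rescaling $\varphi$ by a function of $t$ we have $\varphi_t=B\varphi$. With $r=q+v_y$, this reads
\begin{equation}\label{mKP}
h_t=-(v_{xx}+4v^3+6Ev+3r),\qquad r_x=E_y,\qquad\av r=0 .
\end{equation}
This system is invariant under $(h,r,y)\mapsto(-h,-r,-y)$. So $e^{-h(x,-y,t)}$ is a nowhere vanishing solution of both Lax equations for $\tilde u(x,-y,t)$, and therefore $\tilde u$ solves \eqref{KP}. It equals $\Phi_t\tilde u(0)$ by \eqref{gron}.

Differentiating \eqref{mKP} in $x$ and averaging in $y$ gives \eqref{lawv}. Next multiply the differentiated equation by $2v$ before averaging. Using $\av{vr_x}=-\av{v_yE}$, $v_y=E_x+2vv_x$ and $\av{v^2v_y}=0$, we get
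\[
(\partial_t+\partial_x^3)\av{v^2}=3\partial_x\av{v_x^2+E^2}.
\]
Add $2\kappa$ times the identity $(\partial_t+\partial_x^3)\av v=-\partial_x\av{4v^3+6Ev}$. Since $\av E=\av{2\kappa m-m^2}$, we have
\[
\av{4v^3+6Ev}=\av{4m^3-6\kappa m^2+6Em}-4\kappa^3,
\]
and \eqref{lawm} follows.
\end{proof}

\subsection{One step of the construction in $L^2$}
Fix an even function $0\le\theta\in C_c^\infty(-1,1)$ with integral $1$.

\begin{proposition}\label{step}
Let $u_0\in L^2$ and $\kappa=\kappa(u_0)>0$. There are $\tilde u_0\in L^2$ and bound links $h(t)$, $t\in\R$, of level $\kappa$ such that:
\begin{enumerate}
\item The potentials of $h(t)$ are $\Phi_tu_0$ and $\Phi_t\tilde u_0$, and they satisfy \eqref{spec};
\item $\kappa(\tilde u_0)<\kappa$;
\item For $R\ge1$ and $|X|\ge2R$, the function $V(t,z)=\int\theta(x-z)v(t)$ satisfies
\begin{equation}\label{sign}
\frac1R\int_\R\theta\Big(\frac{z-X}R\Big)V(t,z+4\kappa^2t)\,dz=-\kappa\sgn X+O\big(R^{-1/2}+|t|R^{-3/2}\big),
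\end{equation}
with a constant independent of $t$, $R$ and $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $u_k\in\D$ with $u_k\to u_0$. Let $h_k(t)$ be the links of Lemma \ref{smooth}; their levels $\beta_k$ tend to $\kappa$. Fix $t$ and let $h(t)$ be a limit at $0$. Since $\Phi_tu_k$ converges in $L^2$, Lemma \ref{tails}(2) and its mirror image apply to every sequence $X_k\to\infty$. Hence $v(t)+\kappa\sgn x\in L^2$, and $h(t)$ is bound. By \eqref{mass} the norms of the lower potentials converge to the norm of their weak limit, so the convergence is strong.

Choose the subsequence first for $t=0$; this defines $\tilde u_0$. For any other $t$ pass to a further subsequence. By continuity of $\Phi_t$, the lower potential of $h(t)$ is $\Phi_t\tilde u_0$. The relation \eqref{spec} passes to the limit by Hurwitz's theorem.

(2) By \eqref{spec}, $\kappa(\tilde u_0)\le\kappa$. Suppose that equality holds. Part (1) then gives a bound link $\hat h$ of level $\kappa$ with upper potential $\tilde u_0$. Write $v=v(0)$. The positive function $\rho=e^{\hat h-h(0)}$ is periodic in $y$ and satisfies $\rho_y=(\rho(v+\hat v))_x$. So $\av{\rho(v+\hat v)}$ is constant. On the other hand, every limit at points tending to $\pm\infty$ has $v=\hat v=\mp\kappa$. Thus the integral of $\av{\rho(v+\hat v)}$ over a unit interval is negative far to the right and positive far to the left. This is a contradiction.

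(3) Let $\Theta=\theta(\cdot/R)*\theta$. It is supported in $[-2R,2R]$, has integral $R$, and satisfies $\Theta^{(n)}=O(R^{-n})$. The left side of \eqref{sign} is $R^{-1}\int\Theta(x-X-4\kappa^2t)v(t)$. By \eqref{lawv},
\[
\frac d{dt}\int\Theta(x-X-4\beta_k^2t)v_k=\int\Theta'''v_k+\int\Theta'v_k\big(4(v_k^2-\beta_k^2)+6E_k\big).
\]
By Lemma \ref{local}, $v_k^2-\beta_k^2$ and $E_k$ are bounded in $L^2$, and the $L^2$ norm of $v_k$ on the support of the integrand is $O(R^{1/2})$. So the derivative is $O(R^{-1/2})$. Integrate from $0$ to $t$, let $k\to\infty$, and use $v(0)+\kappa\sgn x\in L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{smooth}, time reversibility and continuity, $\kappa(\cdot)$ is invariant under $\Phi_t$ on all of $L^2$. Iterate Proposition \ref{step}. The $\kappa_j$ decrease strictly, and
\begin{equation}\label{trace}
\|u^{(N)}\|^2=\|u_0\|^2-\sum_{j\le N}\mu(\kappa_j).
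\end{equation}
This proves the inequality, and shows that $\kappa_j\to0$ if $J=\infty$. By \eqref{spec}, $\Sigma(\Phi_tu_0)$ is the union of $\{\kappa_1^2,\dots,\kappa_N^2\}+2\pi i\Z$ and $\Sigma(\Phi_tu^{(N)})$. The latter set lies in $\{\Re\lambda\le\kappa_{N+1}^2\}$. Take $N=J$, or let $N\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s6}

\subsection{The vacuum}

\begin{lemma}\label{mono}\textbf{A monotone quantity.}
For every $M$ there are constants $C_0$ and $K$ with the following property. Let $u(t)$ be as in Lemma \ref{smooth}, with $\|u\|\le M$. Let $c\ge C_0\kappa^2$, $\varepsilon=\min(1,\sqrt{c/2})$ and $\omega(x)=\frac2\pi\arctan e^{\varepsilon x}$. Then for every $X$ the function
\[
t\mapsto\int\omega(x-ct-X)\,(u^2+Km^2)
\]
is nonincreasing.
\end{lemma}

\begin{proof}
We have $|\omega'''|\le\varepsilon^2\omega'$, and $\omega'$ varies by a bounded factor on intervals of length $3$. The functions $m$, $E$ and their derivatives are bounded locally uniformly in $t$, and they tend to zero as $x\to+\infty$. So \eqref{lawm} gives
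\[
\frac d{dt}\int\omega m^2\le-\int\omega'\big(G+\tfrac c2m^2\big).
\]
Lemma \ref{local} gives $\int\omega'(v^2-\kappa^2)^2\le C_1\int\omega'{\mathcal E}$ with $C_1=C_1(M)$. Pointwise,
\begin{align*}
3(E-2\kappa m)^2&\ge2E^2-24\kappa^2m^2,\\
8\kappa m^3&=8\kappa m(v^2-\kappa^2)+16\kappa^2m^2\le C_1^{-1}(v^2-\kappa^2)^2+16(C_1+1)\kappa^2m^2 .
\end{align*}
Hence $\int\omega'G\ge\int\omega'{\mathcal E}-(40+16C_1)\kappa^2\int\omega'm^2$. With $C_0=80+32C_1$ we obtain
\begin{equation}\label{m1}
\frac d{dt}\int\omega m^2\le-\int\omega'{\mathcal E}\le-\frac12\int\omega'u^2 .
\end{equation}

Equation \eqref{KP} gives
\[
\frac d{dt}\int\omega u^2=-\int\omega'(3u_x^2+3q^2+cu^2-4u^3)+\int\omega'''u^2 .
\]
Let $n$ and $g$ be the integrals of $u^2$ and of $u^2+u_x^2+q^2$ over $I^*\times\T$. With $\zeta$ as in Lemma \ref{local}, we have $\frac d{dy}\int_\R\zeta^2u^2dx=-2\int_\R(\zeta^2u)_xq\,dx$. Therefore $\sup_y\|u\|^2_{L^2(I)}\le Cg$. The inequality $\int_I|u|^3dx\le C\|u\|_{H^1(I)}^{1/2}\|u\|_{L^2(I)}^{5/2}$ and H\"older's inequality in $y$ now give
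\[
\int_{I\times\T}|u|^3\le Cg^{3/4}n^{3/4}\le\delta g+C_\delta M^4n .
\]
Sum over $I$ with the weight $\omega'$ and take $\delta$ small. This yields $\frac d{dt}\int\omega u^2\le C_2\int\omega'u^2$ with $C_2=C_2(M)$. By \eqref{m1} we may take $K=2C_2$.
\end{proof}

The lemma needs a ground state. We supply one by adding a small soliton far to the left.

\begin{proposition}\label{vac}
For every $M$ there is $C_*\ge4$ such that, if $\|u_0\|\le M$, $\kappa(u_0)<\kappa\le1$ and $c>C_*\kappa^2$, then $\|\Phi_tu_0\|_{x>ct}\to0$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
Let $t_k\to\infty$. Choose $u_k\in\D$ with $u_k\to u_0$ and $\|\Phi_{t_k}u_k-\Phi_{t_k}u_0\|\to0$. Put $U_k=u_k+Q_\kappa(\cdot+Y_k)\in\D$. The curve $\Phi_tu_k+Q_\kappa(\cdot+Y-4\kappa^2t)$ solves \eqref{KP} with an error which tends to zero in $L^2$ as $Y\to\infty$, uniformly on $[0,t_k]$. By \eqref{gron} and \eqref{far}, we can choose $Y_k>0$ so large that
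\[
\kappa(U_k)\to\kappa,\qquad\|\Phi_{t_k}U_k-\Phi_{t_k}u_0\|_{x>0}\to0 .
\]
For large $k$ we have $\|U_k\|\le M+3$. Let $C_*$ be the constant $C_0$ for the bound $M+3$. Choose $c'\in(C_*\kappa^2,c)$ and put $X_k=(c-c')t_k$. Lemma \ref{mono} with speed $c'$ gives
\[
\tfrac12\|\Phi_{t_k}U_k\|_{x>ct_k}^2\le\int\omega(x-X_k)\big(U_k^2+Km_k(0)^2\big).
\]
The part of the integral over $x>X_k/2$ tends to zero by Lemma \ref{tails}(2). The rest is $O(e^{-\varepsilon X_k/2})$ by Lemma \ref{local}.
\end{proof}

\subsection{Counting the solitons}
Say that $u_0$ is \textbf{resolved above} $c_0>0$ if the following holds. For every $c>c_0$ different from all the speeds $4\kappa_j^2$ of $u_0$, there are $x_j(t)=4\kappa_j^2t+O(t^{2/3})$ such that \eqref{main} holds, where $N$ is the number of speeds greater than $c$.

\begin{proposition}\label{count}
In the setting of Proposition \ref{step}, if $\tilde u_0$ is resolved above $c_0$, then so is $u_0$.
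\end{proposition}

\begin{proof}
We have $\kappa=\kappa_1$, and the data of $\tilde u_0$ are $\kappa_2,\kappa_3,\dots$. Limits of links are taken along arbitrary sequences $t\to+\infty$.

\textbf{Case a)} $c>4\kappa^2$. Choose $c'$ with $\max(c_0,4\kappa^2)<c'<c$. Then $\|\tilde u(t)\|_{x>c't}\to0$. Use \eqref{sign} with $R=(c-c')t/4$ and $X+4\kappa^2t=(c+c')t/2$. It gives a point $z(t)\in[c't+R,ct-R]$ with $V(t,z(t))\le-\kappa+o(1)$. Every limit at $z(t)$ has lower potential $0$, so \eqref{kink} forces $v=-\kappa$ and $P=-\mu(\kappa)/2$. By \eqref{cut} and \eqref{mass},
\[
\|u(t)\|_{x>ct}^2\le\int\chi(x-z(t))\,\tilde u(t)^2+o(1)\to0 .
\]

\textbf{Case b)} $c<4\kappa^2$. Choose $c'\in(c_0,c)$ such that $[c',c]$ contains no speed. Let $\tilde x_2(t),\dots,\tilde x_N(t)$ be the positions of the solitons of $\tilde u$ in $x>c't$.

\emph{The total mass.} Every limit at $ct$ has lower potential $0$, and so $P\le\mu(\kappa)/2$ by \eqref{kink}. Therefore \eqref{cut} and \eqref{mass} give
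\begin{equation}\label{budget}
\limsup_{t\to\infty}\|u(t)\|^2_{x>ct}\le\sum_{j=1}^N\mu(\kappa_j).
\end{equation}

\emph{The new ray.} Use \eqref{sign} with $R=At^{2/3}$ and $X=\pm2R$, where $A$ is a large constant. For large $t$ the continuous function $V(t,\cdot)$ takes both signs within distance $3R$ of $4\kappa^2t$. So it has a zero $x_1(t)=4\kappa^2t+O(t^{2/3})$. Since $\kappa_2<\kappa_1$, every limit at $x_1(t)$ has lower potential $0$. As $\theta$ is even, the condition $V=0$ forces $s=0$ in \eqref{kink}. Hence $u(t)(\cdot+x_1(t))$ tends weakly to $Q_{\kappa_1}$.

\emph{The old rays.} For $2\le j\le N$, every limit at $\tilde x_j(t)$ has lower potential $Q_{\kappa_j}$. By Lemma \ref{vertex} and (A2), its upper potential $U_j$ is one of two fixed translates $Q_{\kappa_j}(\cdot\pm d_j)$, or else it belongs to $\M(\{\kappa_1,\kappa_j\})$. Accordingly, $\|U_j\|^2$ equals $\mu(\kappa_j)$ or $\mu(\kappa_j)+\mu(\kappa_1)$.

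\emph{The count.} Put $\tilde x_1=x_1$ and $U_1=Q_{\kappa_1}$. Every sequence of times has a subsequence along which all the limits $U_j$ exist. The points $\tilde x_j(t)$ recede from each other and from $ct$. Along the subsequence we therefore have
\[
\Big\|u(t)-\sum_{j=1}^NU_j(\cdot-\tilde x_j(t))\Big\|^2_{x>ct}=\|u(t)\|^2_{x>ct}-\sum_{j=1}^N\|U_j\|^2+o(1).
\]
By \eqref{budget}, each $U_j$ is a single soliton and the left side tends to zero. For $j\ge2$ define $x_j(t)=\tilde x_j(t)\pm d_j$, with the signs that minimize the norm in \eqref{main}. Then \eqref{main} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $c_0>0$ and $M=\|u_0\|$. Choose $\kappa\in(0,1]$ with $C_*\kappa^2<c_0$, and then $n$ with $\kappa_{n+1}<\kappa$. By \eqref{trace} and Proposition \ref{vac}, $u^{(n)}$ is resolved above $c_0$, with no solitons. Applying Proposition \ref{count} $n$ times shows that $u_0$ is resolved above $c_0$.

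The positions of the $j$-th soliton obtained from different values of $c<4\kappa_j^2$ differ by $o(1)$, since $u$ converges locally to $Q_{\kappa_j}$ around each of them. So one function $x_j$ serves for all $c$. As $c_0$ is arbitrary, this proves \eqref{main} for $4\kappa_{N+1}^2<c<4\kappa_N^2$, where $\kappa_0=\infty$. Increasing $c$ only shrinks the region.

Finally, \eqref{main} gives $\int u(t)Q_{\kappa_j}(\cdot-x_j(t))\to\mu(\kappa_j)$. The last assertion follows by expanding the square and using $\|u(t)\|=\|u_0\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Choose $N$ with $4\kappa_{N+1}^2<c$. The hypothesis and \eqref{main} give $\|u_0\|^2\le\sum_{j\le N}\mu(\kappa_j)$. By \eqref{trace}, $u^{(N)}=0$. Now apply Lemma \ref{vertex} $N$ times.
\end{proof}

\section{Stability of multisolitons and comparison with \cite{MT}}\label{s7}

\begin{proof}[Proof of Theorem \ref{T3}]
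We first prove a static claim. Suppose that
\begin{equation}\label{opt}
\kappa_j(u_k)\to s_j\quad(j\le N),\qquad\|u_k\|^2\to\sum_{j\le N}\mu(s_j).
\end{equation}
Then a subsequence has the form $u_k=\sum_iU^i(\cdot-z_k^i)+o(1)$ in $L^2$, where $U^i\in\M(S_i)$, the sets $S_i$ partition $S$, and the centers $z_k^i$ recede from each other.

For $N=0$ this is clear. For $N\ge1$ take the links $h_k$ given by Proposition \ref{step} at time $0$. Their lower potentials satisfy \eqref{opt} for $S\setminus\{s_1\}$, so by induction they have such a decomposition. Let $X_k$ maximize $\av{\varphi_k}$. Passing to a subsequence, we may assume that $X_k$ stays at a bounded distance from one of the centers; if it does not, we add it as a new center with $S_i=\emptyset$.

By Lemma \ref{vertex}, the weak limit of $u_k(\cdot+z_k^i)$ lies in $\M(S_i)$ or in $\M(S_i\cup\{s_1\})$. At the center near $X_k$ the limit $\varphi$ is bounded, so $ab>0$ and the second case occurs. The squared norms of the limits add up to at most $\lim\|u_k\|^2$. Hence the second case occurs exactly once, and the remainder tends to zero. This proves the claim.

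Now let $\|w_k-U_k\|\to0$ with $U_k\in\M(S)$. The functions $\Delta_{U_k}$ form a normal family with nonzero limits, they vanish at every $s_j^2$, and $\Delta_{w_k}-\Delta_{U_k}\to0$. By Hurwitz's theorem, each $s_j$ is a limit of soliton parameters of $w_k$. By (A1) and the inequality in Theorem \ref{T1}, all other parameters of $w_k$ tend to zero. So \eqref{opt} holds for $u_k=\Phi_{t_k}w_k$, whatever the times $t_k$. The claim and (A3) give $\operatorname{dist}(u_k,\M(S))\to0$, and the theorem follows.
\end{proof}

\begin{remark}\textbf{Comparison with \cite{MT}.}
For $N=1$, Theorems \ref{T2} and \ref{T3} give back the orbital and asymptotic $L^2$ stability of a line soliton. In \cite{MT} the Miura map is inverted perturbatively near a kink. Here it is inverted by the ground state, which exists for data of any size, and for this reason the step can be iterated.
\end{remark}

\begin{example}\textbf{Purely transverse data emit a soliton.}
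If $u_0\ne0$ and $\av{u_0}\ge0$, then at least one soliton appears in \eqref{main}. This applies to $u_0=f(x)\cos2\pi y$ for every $f\ne0$ in $L^2(\R)$, however small.
\end{example}

\begin{proof}
Suppose that $\kappa(u_0)=0$. By \eqref{far}, $u_0$ is an $L^2$ limit of potentials $u_k+Q_{1/k}(\cdot+Y_k)\in\D$ which have ground states. A limit of their links at $0$ has level $0$ and upper potential $u_0$. By \eqref{id},
\[
\av v'=-\av{v^2}-\av{u_0}\le-\av v^2 .
\]
The only solution of this inequality on the whole line is $\av v=0$. Hence $v=0$, and $u_0=h_y$ does not depend on $x$. Since $u_0\in L^2$, it vanishes, which is a contradiction.
\end{proof}

\appendix
\section{KdV multisolitons as a positroid cell}\label{app}

For $S=\{s_1>\dots>s_N>0\}$, the family $\M(S)$ consists of the functions
\[
U=2\partial_x^2\log|{\rm Wr}(g_1,\dots,g_N)|,\qquad g_j=e^{-s_jx}+(-1)^{N-j}w_je^{s_jx},\quad w_j>0 .
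\]
These are the multi--line solitons with phases $\pm s_j$ whose Le--network consists of $N$ nested paths with weights $w_j$. They form an $N$--dimensional cell of $Gr^{\rm TNN}(N,2N)$, and the corresponding curve of \cite{AG} has $N$ finite ovals. We use three known properties.
\begin{enumerate}
\item[(A1)] $U$ decays exponentially, the eigenvalues of $\partial_x^2+U$ are the $s_j^2$, and $\|U\|^2=\sum_j\mu(s_j)$.
\item[(A2)] Let $\kappa>s_1$. The functions
\[
F_\pm=\big|{\rm Wr}(g_1,\dots,g_N,e^{\pm\kappa x})/{\rm Wr}(g_1,\dots,g_N)\big|
\]
solve $F''+UF=\kappa^2F$ and are comparable to $e^{\pm\kappa x}$ on $\R$. For $a,b>0$ the potential $U+2\partial_x^2\log(aF_++bF_-)$ lies in $\M(S\cup\{\kappa\})$. The potential $U+2\partial_x^2\log F_\pm$ lies in $\M(S)$, and has the weights $w_j\big(\frac{\kappa-s_j}{\kappa+s_j}\big)^{\pm1}$. These statements follow from Crum's formula \cite{Cr}.
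\item[(A3)] Suppose that the sets $S_i$ partition $S$, that $U^i\in\M(S_i)$, and that $|z_k^i-z_k^l|\to\infty$ for $i\ne l$. Then the $L^2$ distance from $\sum_iU^i(\cdot-z_k^i)$ to $\M(S)$ tends to zero \cite[Section 3]{KV}.
\end{enumerate}

\end{document}
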